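\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hc}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sm}{\setminus}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ph}{\varphi}
\newcommand{\tS}{\widetilde S}

\begin{document}

\title[Fatou--Shishikura inequality for invariant sets]
{A Fatou--Shishikura inequality for invariant sets and measures of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map of degree $d\ge2$. By the Fatou--Shishikura inequality, $f$ has at most $2d-2$ non-repelling cycles. We prove the same bound for the number of pairwise disjoint compact invariant sets on which $f$ is not expanding, as long as they stay out of Siegel disks and Herman rings. In particular, the Julia set contains at most $2d-2$ non-expanding minimal sets.

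The inequality follows from a statistical form of Fatou's theorem: given such a set $Y$, for every large $n$ some critical orbit spends all but $o(n)$ of its first $n$ steps near $Y$. We also show that every ergodic measure with non-positive Lyapunov exponent, other than those carried by rotation domains, is a limit of time averages along a critical orbit.
\end{abstract}

\maketitle

\section{Introduction}

Whenever a rational map fails to be expanding, one expects a critical point to be responsible. For periodic orbits this expectation comes with a sharp count: a rational map of degree $d\ge2$ has at most $2d-2$ non-repelling cycles. For polynomials, Blokh, Childers, Levin, Oversteegen and Schleicher \cite{bclos} gave each such cycle a critical orbit of its own. They also added certain non-periodic objects, the wandering branch continua, to the count. In this paper periodicity is removed from the inequality altogether.

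\begin{itemize}
\item \emph{Arbitrary non-expanding compact invariant sets} are counted. Examples are attracting, parabolic and Cremer cycles, boundaries of rotation domains, invariant curves in the Julia set with irrational rotation number, and supports of measures with zero Lyapunov exponent.
\item Critical orbits are attached to these sets \emph{statistically}: the orbit spends almost all of its time near the set. Hence one orbit cannot serve two disjoint sets at once.
\item \emph{Invariant measures} with non-positive exponent are generated by critical orbits.
\item The results hold for all rational maps. There are no arithmetic, combinatorial or topological assumptions.
\end{itemize}

Let $f$ be a rational map of degree $d\ge2$, with Julia set $J$ and set of critical points $\Crit$. Distances and derivatives are spherical unless stated otherwise. A set $Y$ is \emph{invariant} if $f(Y)\subset Y$. A non-empty compact invariant set is \emph{expanding} if $|(f^n)'|>1$ on it for some $n$, and \emph{non-expanding} otherwise. Thus a cycle is non-expanding exactly when it is non-repelling. A \emph{rotation domain} is a Siegel disk or a Herman ring. The \emph{Lyapunov exponent} of an invariant probability measure $\mu$ is $\chi(\mu)=\int\log|f'|\,d\mu$. We write $\nu_n(z)$ for the uniform probability distribution on the sequence $z,f(z),\dots,f^{n-1}(z)$.

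The first theorem attaches critical orbits to sets and to measures.

\begin{thm}\label{assoc}
The following holds for every rational map $f$ of degree $d\ge2$.
\begin{enumerate}
\item If $Y$ is a non-expanding compact invariant set which meets no rotation domain, then
\[
\lim_{n\to\infty}\ \min_{c\in\Crit}\ \frac1n\sum_{j=0}^{n-1}\dist(f^j(c),Y)=0 .
\]
\item If $\mu$ is an ergodic invariant probability measure with $\chi(\mu)\le0$ which gives no mass to rotation domains, then there are $c\in\Crit$ and $n_i\to\infty$ such that $\nu_{n_i}(c)\to\mu$ weakly.
\end{enumerate}
\end{thm}

Since part (1) concerns \emph{all} large times, it turns into a count.

\begin{thm}[The Fatou--Shishikura inequality for invariant sets]\label{ineq}
Let $Y_1,\dots,Y_k$ be pairwise disjoint non-expanding compact invariant sets which meet no rotation domain. Then $k$ is at most the number of grand orbits of critical points. In particular,
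\[
k\le 2d-2 .
\]
If $f$ is a polynomial and the sets lie in $\C$, then only critical points with bounded orbits need be counted, and $k\le d-1$.
\end{thm}

\begin{cor}\label{conseq}
\begin{enumerate}
\item The Julia set contains at most $2d-2$ non-expanding minimal sets. In particular, it contains at most $2d-2$ infinite minimal sets on which $f$ is injective.
\item If $\nu_n(c)$ converges for every $c\in\Crit$, then there are at most $2d-2$ ergodic measures with $\chi\le0$ which give no mass to rotation domains.
\item If $f$ is a polynomial with only one finite critical point, then any two non-expanding compact invariant subsets of $J$ intersect.
\end{enumerate}
\end{cor}

Some comments on these statements and on earlier work follow.

\begin{enumerate}
\item Fatou proved that every attracting or parabolic cycle attracts a critical orbit. The sharp count of non-repelling cycles is due to Douady and Hubbard \cite{dh} for polynomials and to Shishikura \cite{sh} for rational maps. Epstein \cite{ep} gave another proof and a refinement. These arguments perturb the multipliers of cycles, actually or infinitesimally. Kiwi \cite{ki} and the authors of \cite{bclos} instead separate the cycles of a polynomial by external rays. Shishikura's examples show that the bound in Theorem~\ref{ineq} is attained.

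\item The closest earlier result on general invariant sets is Ma\~n\'e's theorem \cite{ma}. It says that a non-expanding compact invariant subset of $J$ without critical or parabolic points meets the limit set of a recurrent critical point. This gives no count, because one limit set can be the whole of $J$.

\item The statistics of the critical orbit were determined by Avila and Cheraghi \cite{ac} for quadratic polynomials with a neutral fixed point of high type. For recent work on neutral fixed points of polynomials see \cite{dll,dlz}, and for the unique ergodicity of hedgehogs see \cite{pm}. For interval maps, the link between measures of zero exponent and the critical orbit goes back to Hofbauer and Keller \cite{hk}.

\item Corollary~\ref{conseq} applies to every infinitely renormalizable quadratic polynomial. The intersection of the orbits of its small Julia sets contains no expanding set, by a theorem of Levin and Przytycki \cite{lp}. Hence this intersection, whose components can be non-degenerate wandering continua, contains exactly one minimal set.

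\item Ergodic measures cannot be counted without an assumption. A single real quadratic map can have infinitely many ergodic measures of zero exponent on its postcritical set \cite{cr}. Rotation domains must be excluded as well, since they are foliated by non-expanding curves. Their boundaries are allowed, but boundaries which intersect cannot be counted separately in Theorem~\ref{ineq}. To that extent it does not contain the classical inequality. Finally, we do not prove that one and the same critical point realizes the limit in Theorem~\ref{assoc}(1).

\item Three ideas used below come from elsewhere. Buff and Ch\'eritat \cite{bc} followed the conformal radius of a shrinking sequence of domains around a neutral point. Paying for dynamical features with the hyperbolic area of a sphere punctured at critical values is the method of Ye \cite{ye}; see also \cite{lim}. Our treatment of close returns is modelled on the thick-thin decomposition of hyperbolic surfaces.
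\end{enumerate}

To see why critical points appear, let $\alpha\in J$ be a neutral fixed point. Remove from the sphere the $n$-th preimage of a suitable invariant set, and call the remainder $X_n$. The hyperbolic density of $X_n$ at $\alpha$ tends to infinity. As $|f'(\alpha)|=1$, all this growth is caused by the branching of $f\colon X_{n+1}\to X_n$. The influence of a critical point decays exponentially with its hyperbolic distance. So some critical point should lie at distance $O(\log n)$ from $\alpha$. Section~\ref{close} proves this for all large $n$, and for any non-expanding set in place of $\alpha$.

A path of hyperbolic length $O(\log n)$ can be long on the sphere. Section~\ref{short} shows that its endpoints nevertheless have almost the same time averages. If many images of the path are large, they crowd each other and produce an approximate symmetry of $X_n$. A symmetry close to a flow forces the averages to be almost constant. A symmetry of finite order $m$ leaves room for only boundedly many different values, because $f^m$ has only $O(m)$ critical values.

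\section{Preliminaries}

We use the classification of Fatou components, Sullivan's theorem, the finiteness of the set of periodic Fatou components, and Fatou's theorem quoted above; see \cite{mi}. Spherical disks are denoted by $D(z,r)$, and hyperbolic balls in the unit disk $\D$ by $B(\zeta,R)$. Hyperbolic metrics have curvature $-1$. For a holomorphic map $\ph$ between hyperbolic open sets, $\|\ph'\|\le1$ is the norm of its derivative in the hyperbolic metrics. We write $\osc_S a$ for the oscillation of a function $a$ on a set $S$.

\subsection{Uniformly perfect sets}
A compact set $E\subset\hc$ with more than one point is \emph{uniformly perfect} if the annuli in $X=\hc\sm E$ which separate $E$ have bounded moduli. Let $\delta=\dist(\cdot,E)$, and let $\rho$ be the density of the hyperbolic metric of $X$ with respect to the spherical one. The following facts are standard \cite{bp,po,gm}. Their constants depend only on the bound for the moduli and on a lower bound for $\diam E$.

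\begin{enumerate}
\item[(U1)] The injectivity radius of $X$ is at least some $r_0\in(0,1]$.
\item[(U2)] $C^{-1}\le\rho\delta\le C$, and $\log\rho$ is $C$-Lipschitz in the hyperbolic metric.
\item[(U3)] Let $b\in E$ and $0<s<t$. Brownian motion, started on one side of the annulus $\{s<\dist(z,b)<t\}$ and stopped on $E$, reaches the other side with probability at most $C(s/t)^\kappa$, where $0<\kappa\le1$.
\end{enumerate}

We run Brownian motion $B_t$ on $X$ in hyperbolic time. It is a time change of spherical Brownian motion stopped on $E$. Up to a time change, holomorphic maps send Brownian motion to Brownian motion.

\subsection{Almost isometries of the disk}
Let $G$ be the group of conformal automorphisms of $\D$.

\begin{lem}\label{pick}
Let $\ph\colon\D\to\D$ be holomorphic with $\|\ph'(0)\|\ge1-\eta$. There is $g\in G$ such that on $B(0,t)$
\[
\dist_\D(\ph,g)\le C\eta e^{2t}\quad\text{and}\quad \|\ph'\|\ge1-C\eta e^{2t},
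\]
provided $C\eta e^{2t}\le1$.
\end{lem}

\begin{proof}
Normalize so that $\ph(0)=0$ and $\ph'(0)>0$. The function $1-\ph(\zeta)/\zeta$ has non-negative real part, and its value at $0$ lies in $[0,\eta]$. So its modulus on $B(0,t)$ is at most $\eta e^t$. This gives the first estimate with $g=\mathrm{id}$. The Cauchy inequality gives the second.
\end{proof}

The Lie algebra $\mathfrak g$ of $G$ consists of the Killing fields of $\D$. For $v\in\mathfrak g$ let $\|v\|_\zeta$ be the Euclidean norm of the pair formed by the velocity and the angular velocity of the flow at $\zeta$. Then $\|v\|_\zeta\le Ce^{\dist_\D(\zeta,\zeta')}\|v\|_{\zeta'}$. Give $G$ the left-invariant metric defined by $\|\cdot\|_0$. If $\pi\colon\D\to X$ is a universal covering with deck group $\Gamma$, then $\Gamma\backslash G$ is the unit tangent bundle of $X$. We call its points \emph{frames}.

\begin{lem}\label{commute}
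Let $\theta>0$ be small, $\|v\|_\zeta=\theta$ and $\|v'\|_\zeta\le\theta/2$. Suppose that $\exp v\circ\exp v'$ and $\exp v'\circ\exp v$ are $\eta$-close on $B(\zeta,1)$. Then $\|v'-tv\|_\zeta\le C\eta/\theta$ for some $|t|\le1/2$.
\end{lem}

\begin{proof}
We have $\mathrm{Ad}(\exp v)v'-v'=O(\eta)$, whence $[v,v']=O(\eta)$. The bracket is an isomorphism $\bigwedge^2\mathfrak g\to\mathfrak g$, so $v\wedge v'=O(\eta)$. Let $tv$ be the orthogonal projection of $v'$ onto the line of $v$.
\end{proof}

\section{The tools: obstacles and their preimages}

\subsection{Obstacles}
Fix a compact invariant set $Z\subsetneq J$, possibly empty. It is nowhere dense in $J$. In each Herman ring choose one of the curves of the invariant foliation, so that the chosen curves form an invariant set. They cut the sphere into finitely many regions, each of which meets $J$.

In each region take a repelling periodic point which lies neither in $Z$ nor in a critical orbit. An inverse branch fixing this point and a branch along a homoclinic orbit generate a Cantor repeller for an iterate of $f$. It can be placed in a disk disjoint from $Z$. Let $\La_0$ be the union of the orbits of these repellers. Then $\La_0\subset J\sm Z$ is compact, invariant and expanding. By bounded distortion, each of the repellers is uniformly perfect, and so is $\La_0$.

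\begin{dfn}
A \emph{core} is a compact invariant subset of the Fatou set consisting of the following pieces:
\begin{itemize}
\item a closed Jordan disk around each attracting periodic point, mapped into the interior of the next one;
\item a closed disk bounded by an invariant curve in each Siegel disk;
\item a closed annulus bounded by invariant curves, and containing the chosen curve, in each Herman ring.
\end{itemize}
We fix one core, and from now on consider only cores which contain it. An \emph{obstacle} is a set $\La=\La_0\cup\La_1$, where $\La_1$ is a core.
\end{dfn}

Every core lies in the interior of a larger one. Given an obstacle $\La$, put
\[
X_k=\hc\sm f^{-k}(\La),\qquad \delta_k=\dist(\cdot,f^{-k}(\La)).
\]
Let $\rho_k$ and $\dist_k$ be the hyperbolic density and distance in $X_k$. The distance is infinite between different components, and to points outside $X_k$. The sets $X_k$ decrease, and $f$ maps $X_{k+1}$ to $X_k$. Hence $f^j\colon X_k\to X_l$ does not increase lengths whenever $l\le k-j$.

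\emph{The constants $C$ and $\kappa$ below depend only on $f$, $\La_0$ and the core fixed above. They do not depend on the obstacle.} On the other hand, the meaning of ``$n$ is large'' and of $o(1)$ may depend on the obstacle.

The next lemma is proved like the uniform perfectness of Julia sets \cite{mr}.

\begin{lem}\label{perfect}
The sets $f^{-k}(\La)$ are uniformly perfect, with a bound independent of $k$ and $\La$. Thus {\rm(U1)--(U3)} hold for all $X_k$ with the same constants.
\end{lem}

\begin{proof}
The components of cores have diameters bounded below. So an annulus of large modulus which separates $\La$ must separate $\La_0$. This settles the case $k=0$.

Let $\gamma$ be the central curve of a separating annulus of large modulus in $X_k$. For $j\le k$ the curve $f^j(\gamma)$ has small hyperbolic length in $\hc\sm\La_0$. Hence it lies in a small disk $W_j$. Let $U$ be the side of $\gamma$ contained in $W_0$. By induction $f^j(U)\subset W_j$. Indeed, $f^{j+1}(U)\subset f(W_j)$ is a small open set whose boundary lies in $W_{j+1}$. Now $U$ meets $f^{-k}(\La)$, so $f^k(\gamma)$ winds around a point of $\La$ inside $W_k$. It is therefore a short non-contractible curve in $X_0$. This contradicts the case $k=0$.
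\end{proof}

\subsection{Time averages}
A \emph{test function} is a $1$-Lipschitz function $p\colon\hc\to[-4,4]$. Its time averages are
\[
p_w=\frac1w\sum_{j=0}^{w-1}p\circ f^j .
\]
All estimates below are uniform in $p$.

\begin{dfn}
A real function $a$ on a hyperbolic open set is \emph{$\e$-calm} if it is $\e$-Lipschitz in the hyperbolic metric and, for every starting point, Brownian motion satisfies $\sup_t|a(B_t)-a(B_0)|\le\e$ with probability at least $9/10$.
\end{dfn}

The lift of an $\e$-calm function to the universal cover is $\e$-calm.

\begin{lem}\label{calm}
For every $\e>0$ there is an obstacle with the following property. If $w$ is large, $k\ge2w$ and $I\subset\{0,\dots,w-1\}$, then $\frac1w\sum_{j\in I}p\circ f^j$ is $\e$-calm on $X_k$.
\end{lem}

\begin{proof}
Let $\sigma>0$ be small. The points at distance at least $\sigma/2$ from $J$ form a compact subset $K$ of the Fatou set. If the core is large enough, some iterate of $f$ maps into it all points of $K$ outside the parabolic basins. Each orbit visits the rest of $K$ a bounded number of times. Also, the preimages of $\La_0$ are dense in $J$. So for large $w$ and $z\in X_k$ we have $\delta_{k-j}(f^j(z))\le\sigma$ for all but at most $\sigma w$ values $j<w$.

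By the Schwarz lemma and (U2),
\[
|(f^j)'(z)|\le C\rho_k(z)\,\delta_{k-j}(f^j(z)).
\]
Hence our function is $C\sigma$-Lipschitz. If $\delta_{k-j}(f^j(z))\le\sigma$, then by (U3) the path $f^j(B_t)$ ever moves by more than $\sqrt\sigma$ with probability at most $C\sigma^{\kappa/2}$. So the expected supremum of the change of our function along $B_t$ is at most $C\sigma^{\kappa/2}$. Take $\sigma$ small and apply Markov's inequality.
\end{proof}

\subsection{The influence of a critical point}

\begin{lem}\label{defect}
Let $x\in X_{k+1}$ and $R=\dist_{k+1}(x,\Crit)\ge2$. Then
\[
0\le\log\rho_{k+1}(x)-\log\rho_k(f(x))-\log|f'(x)|\le Ce^{-\kappa R}.
\]
\end{lem}

\begin{proof}
The middle term is $-\log\|f'(x)\|$ for the map $f\colon X_{k+1}\to X_k$.

\emph{First we bound $\|f'\|$ from below.} Suppose that $\dist_{k+1}(z,\Crit)\ge1$. Then $\dist(z,\Crit)\ge\delta_{k+1}(z)/4$. Since $|f'|$ is comparable to the product of the distances to the critical points, $|f'|\le C|f'(z)|$ on $D(z,\delta_{k+1}(z))$. Hence $\delta_k(f(z))\le C|f'(z)|\delta_{k+1}(z)$. By (U2), $\|f'(z)\|\ge\kappa$, after decreasing $\kappa$ if necessary.

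Now lift $f$ to a map $\ph\colon\D\to\D$ fixing $0$, where $0$ represents $x$ and $f(x)$. Then $\|\ph'\|\ge\kappa$ on $B(0,R-1)$. So the local inverse of $\ph$ continues along all radii of $B(0,\kappa(R-1))$, and maps this ball into $\D$. By the Schwarz lemma, $\|\ph'(0)\|\ge\tanh(\kappa(R-1)/2)$.
\end{proof}

\section{Non-expanding sets are close to critical points}\label{close}

\begin{prop}\label{apriori}
Suppose that $Z$ is non-expanding and contains no critical point. There is a constant $A$ such that, for every obstacle and all large $n$,
\[
\dist_n(Z,\Crit)\le A\log n .
\]
\end{prop}

\begin{proof}
There are points $x_n\in Z$ with $|(f^n)'(x_n)|\le1$, and $\log|f'|$ is continuous on $Z$. So a weak limit $\mu$ of the measures $\nu_n(x_n)$ is an invariant measure on $Z$ with $\chi(\mu)\le0$. Note that $Z\subset X_k$ for all $k$. Suppose that $\dist_n(Z,\Crit)>A\log n$ for a large $n$. The constant $A$ will be fixed below.

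\emph{We first find a point near which little happens between the levels $n$ and $3n$.} For $k\ge n$, the expression in Lemma~\ref{defect} is at most $Cn^{-\kappa A}$ on $Z$. Integrating it against $\mu$ and summing over $n\le k<3n$ gives
\[
\int\log(\rho_{3n}/\rho_n)\,d\mu\le Cn^{1-\kappa A}.
\]
Hence there is $x\in Z$ at which both the inclusion $X_{3n}\to X_n$ and the map $f^{2n}\colon X_{3n}\to X_n$ have derivative of norm at least $1-Cn^{1-\kappa A}$. Put $x'=f^{2n}(x)\in Z$. Let $V$ be the set of critical values of $f^{2n}$, so that $|V|\le4dn$.

\emph{Next we find a point which is near $J$ but far from $V$.} Put $t=(8/\kappa)\log n$. We claim that there is $K_1$, depending on the obstacle, with the following property. For every $K_2$ and all large $n$ there is $y'\in X_n$ such that
\begin{equation}\label{yprime}
\begin{gathered}
\dist_n(x',y')\le t,\qquad \delta_n(y')\le1/n,\\
\dist(y',J)\le K_1\delta_n(y'),\qquad \dist(y',V)\ge K_2\delta_n(y').
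\end{gathered}
\end{equation}

Run Brownian motion in $X_n$ from $x'$, and put $y'=B_t$ and $r=\delta_n(x')$. Hyperbolic Brownian motion has speed $1/2$. So the first condition holds with probability $1-o(1)$.

By the curvature equation, the hyperbolic Laplacian of $\log\rho_n$ is at least $1$. By (U2) its gradient is bounded. Thus $\log\rho_n(B_s)-s/2$ is a submartingale whose martingale part has variance $O(s)$. With probability $1-o(1)$ we therefore have $\log\rho_n(y')\ge\log\rho_n(x')+t/4$. This gives $\delta_n(y')\le Crn^{-2/\kappa}$, and so the second condition.

Suppose that in addition $\dist(y',e)<K_2\delta_n(y')$ for some $e\in V$. Then the path has come within $CK_2rn^{-2/\kappa}$ of a point of $f^{-n}(\La)$ nearest to $e$. It started at distance at least $r$ from that point. By (U3) this has probability $O(n^{-2})$ for each $e$. So the fourth condition also holds with probability $1-o(1)$.

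The path $f^n(B_s)$ is a Brownian path from $f^n(x')\in Z$, stopped on $\La$. Every component of the complement of the core contains a part of $\La_0$ of positive capacity. Hence this path ends on $\La_0$ with probability at least some $q>0$, which depends only on the obstacle. In that case $B_s$ ends on $J$. But if $\dist(y',J)>K_1\delta_n(y')$, then by (U3) the remaining path ends on $J$ with probability at most $CK_1^{-\kappa}$. Choose $K_1$ so that this is less than $q/2$. Then the third condition holds with probability at least $q/2$. This proves \eqref{yprime}.

\emph{Now we pull $y'$ back.} Fix $A$ with $\kappa A>16/\kappa+2$. This choice does not depend on the obstacle. By Lemma~\ref{pick}, both the inclusion and $f^{2n}$ are almost isometries up to distance $t+2$ from $x$. Hence there is $y$ with $f^{2n}(y)=y'$, $\dist_{3n}(x,y)\le t+2$ and
\begin{equation}\label{size}
\delta_n(y)\le C\delta_{3n}(y)\le C\,\delta_n(y')/|(f^{2n})'(y)| .
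\end{equation}

The disk $D'=D(y',K_2\delta_n(y'))$ is small and misses $V$. For $j\le2n$, let $\ph_j$ be the univalent branch of $f^{-j}$ on $D'$ along the orbit of $y$. The disk misses one of two fixed cycles of period at least $3$, and all $\ph_j$ omit that cycle. By the theorems of Montel and Koebe, they have distortion at most $2$ on a concentric disk $D''$ of radius $K_2\delta_n(y')/C$. Let $E$ be the concentric disk of half that radius. By \eqref{yprime} and \eqref{size}, we can fix $K_2$ so large that $E$ meets $J$ and $\ph_{2n}(E)$ meets $f^{-n}(\La)$. Then $\ph_n(E)$ contains $f^n(y)$, a point of $J$, and a point $u\in\La$.

Suppose that $u$ lies in the core. Then $\diam\ph_n(E)\ge\dist(J,\La_1)$. So $\ph_n(D'')$ contains a disk centered on $J$ whose radius is independent of $n$. For large $n$ the $f^n$-image of that disk contains $J$. This is impossible, since it lies in $D'$.

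Hence $u\in\La_0$, and $|(f^n)'(u)|$ is exponentially large in $n$. So $\diam\ph_n(E)$, and with it $\delta_0(f^n(y))$, is exponentially small. On the other hand, $f^n(x)\in Z$ and $\dist_0(f^n(x),f^n(y))\le t+2$. By (U2), $\delta_0(f^n(y))\ge n^{-C}$ for large $n$. This contradiction completes the proof.
\end{proof}

\section{Time averages along short paths}\label{short}

\begin{thm}\label{paths}
For all $A>0$ and $\e'>0$ there is an obstacle $\La'$ with the following property. Let $n$ be large and $N=\lfloor n/3\rfloor$. If $x$ and $y$ are at hyperbolic distance at most $A\log n$ in $\hc\sm f^{-n}(\La')$, then $|p_N(x)-p_N(y)|\le\e'$ for every test function $p$.
\end{thm}

We fix some notation for the whole section. Let $\e>0$, and let $\La=\La_0\cup\La_1$ be given by Lemma~\ref{calm}. \emph{The sets $X_k$ refer to $\La$.} Let $\La'=\La_0\cup\La_1'$, where the core $\La_1'$ contains $\La_1$ in its interior. Every path considered below is an image $f^j(\gamma)$, $j\le n/2$, of a path $\gamma$ in $\hc\sm f^{-n}(\La')$. So its first $n/2$ images avoid $\La_1'$.

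We use two small constants, independent of $\e$. The constant $\tau\le1/20$ is fixed after Lemma~\ref{two}. Then $\lambda>0$ is chosen much smaller than $\tau$. Put
\[
R=\lambda\log n,\qquad Q=e^R=n^\lambda .
\]
A quantity is \emph{moderate} if it is at most $Q^C$, and \emph{negligible} if it is at most $n^{-\tau/2}Q^C$. Here $C$ does not depend on $\lambda$. Only finitely many such bounds occur. So we may take $\lambda$ so small that each product of a negligible and a moderate quantity below tends to $0$.

Let $S$ be a path of length at most $R$ in $X_l$, and let $k\le l$. Call a holomorphic map $\ph\colon X_l\to X_k$ \emph{$\eta$-isometric near $S$} if $\|\ph'\|\ge1-\eta$ at some point within distance $1$ of $S$. For negligible $\eta$, Lemma~\ref{pick} then gives $\|\ph'\|\ge1-\eta Q^C$ up to distance $20R$ from $S$.

Suppose that both $\ph$ and the inclusion $X_l\to X_k$ are $\eta$-isometric near $S$. Let $\pi\colon\D\to X_k$ be the universal covering of the component containing $S$, with $\pi(0)$ the initial point of $S$. Apply Lemma~\ref{pick} to lifts of the two maps. We find that $\pi(B(0,10R))\subset X_l$, and that for some $g\in G$
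\begin{equation}\label{model}
\dist_k(\ph\circ\pi,\ \pi\circ g)\le\eta Q^C\quad\text{on }B(0,10R).
\end{equation}
We call $g$ a \emph{model} of $\ph$. Every element of the frame $\Gamma g$ is a model as well. The lift of $S$ starting at $0$ is denoted by $\tS$.

\subsection{Calm functions with a symmetry}

\begin{lem}\label{symm}
Let $a$ be $\e$-calm on $\D$, and let $0\ne v\in\mathfrak g$. Suppose that $|a\circ\exp v-a|\le\eta$ on $B(0,5R)$. Then on the set
\[
\{\zeta\in\overline{B(0,R)}:\|v\|_\zeta\le1\}
\]
the oscillation of $a$ is at most $C\e+C\eta Q^{10}/\|v\|_0$.
\end{lem}

\begin{proof}
The flow of $v$ is elliptic, hyperbolic or parabolic. Accordingly, let $h$ be the distance to its fixed point, the signed distance to its axis, or the Busemann function increasing away from its fixed point at infinity. The flow lines are the level curves of $h$. They are circles or circular arcs.

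\emph{Let $\ell$ be a flow line of speed at most $1$. We show that $a$ is almost constant on $\ell\cap B(0,5R)$.} If $\ell$ is a circle of radius at most $1$, the Lipschitz bound suffices. Otherwise the speed at $\xi\in\ell$ is comparable to $\|v\|_\xi$, and so is at least $Q^{-5}\|v\|_0/C$. The set $\ell\cap B(0,5R)$ is connected and has length at most $CQ^5$. So one passes from any of its points to within distance $1$ of any other in at most $CQ^{10}/\|v\|_0$ steps of $\exp(\pm v)$, without leaving the ball. Thus the oscillation is at most $2\e+C\eta Q^{10}/\|v\|_0$.

Now let $\zeta,\zeta'$ be two points of the given set, with $h(\zeta)\le h(\zeta')$. In the hyperbolic case assume first that $h(\zeta)\ge0$. By convexity, $h$ grows at rate at least $1/2$ along one third of the geodesic rays from $\zeta$. Since $h(\zeta')-h(\zeta)\le2R$, Brownian motion from $\zeta$ meets the flow line of $\zeta'$ before leaving $B(\zeta,4R)$ with probability at least $1/3$. As $1/3>1/10$, that flow line contains a point of $B(0,5R)$ at which $a$ is within $\e$ of $a(\zeta)$. This gives the estimate.

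In the hyperbolic case the side $h\le0$ is symmetric. Points on opposite sides are both compared with the point of the axis on the segment joining them.
\end{proof}

\subsection{Almost periodic paths}

The next lemma shows that a disk on which an iterate is very close to the identity must use up critical values.

\begin{lem}\label{two}
There is a constant $K$ with the following property. For every $\beta>0$ and all sufficiently small $\tau>0$, independent of $\e$, there is $r_*>0$ such that the following holds for large $n$. Let $n^\tau\le T\le2n^\tau$, $y\in X_T\sm\La_1'$ and $r=\delta_T(y)\le r_*$. Suppose that an iterate $F=f^m$, $m\ge1$, moves each point of $D(y,r/10)$ by at most $Cn^{-\beta}r$. Then $F$ has two critical values in $D(y,Kr)$ at distance at least $r/K$ from each other.
\end{lem}

\begin{proof}
Choose $r_*$ so that $Kr_*$ is small compared with $\diam\La_0$ and with $\dist(\La_1,\hc\sm\La_1')$. Suppose that the conclusion fails. Then for some point $e$ the region
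\[
\Omega=\{z\in D(y,Kr):\dist(z,e)>r/K\}
\]
contains no critical value of $F$. Let $\Omega_i$ be the set of its points at distance greater than $ir/K$ from $\partial\Omega$.

Near $y$ there is a branch of $F^{-1}$ close to the identity. Every point of $\Omega_1$ is reached from there by a chain of disks in $\Omega$, whose number and relative sizes are controlled by $K$. Continue the branch along the chain. On each disk it is univalent and close to the identity on a definite subdisk. So outside that subdisk it omits a definite disk. Montel's theorem and the two constants theorem, applied disk by disk, show that it stays within $n^{-\beta'}r$ of the identity. Here $\beta'>0$ depends only on $\beta$ and $K$.

Two branches of $F^{-1}$ on a disk coincide if their images meet. Hence these continuations define a single branch on $\Omega_1$. Therefore $F$ moves the points of $\Omega_2$ by $O(n^{-\beta'}r)$. Take $\tau<\beta'/2$. Then $F^j$ moves the points of $\Omega_3$ by $o(r)$ for all $j\le T$.

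\emph{We claim that $\Omega_5\subset X_T$.} Suppose that $z\in\Omega_5$ and $f^T(z)\in\La$. Then $u=F^T(z)$ lies in $\La\cap\Omega_4$, and $|(F^T)'(u)|\le2$. Since $\La_0$ is expanding and $T$ is large, $u\notin\La_0$. By the choice of $r_*$, also $u\notin\La_1$. This proves the claim.

There is a point of $f^{-T}(\La)$ at distance $r$ from $y$. By the claim it lies within $6r/K$ of $e$. So the annulus $\{6r/K<\dist(z,e)<r\}$ lies in $\Omega_5$ and separates $f^{-T}(\La)$. For large $K$ this contradicts Lemma~\ref{perfect}.
\end{proof}

By Beurling's projection theorem and the two constants theorem \cite{gm}, there is an absolute $\beta>0$ such that the following holds for large $n$. Let $\ph\colon B(\zeta,2)\to\D$ be holomorphic and move all points by at most $1$. Suppose that it moves the points of a continuum joining $\zeta$ to $\partial B(\zeta,1/2)$ by at most $2n^{-1/9}$. Then it moves all points of $B(\zeta,1)$ by at most $n^{-\beta}$. We fix this $\beta$, and then fix $\tau\le1/20$ by Lemma~\ref{two}. Put
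\[
W=\lfloor n^{\tau/2}\rfloor .
\]

\begin{lem}\label{periodic}
Let $S$ be a path of length at most $R$ in $X_{\lfloor n/4\rfloor}$, and let $m_0$ be a moderate positive integer. Suppose that
\[
\dist_{\lfloor n/4\rfloor}(f^{m_0}(z),z)\le n^{-1/9}\quad\text{for all }z\in S .
\]
Then $\osc_Sp_W\le C\e+o(1)$.
\end{lem}

\begin{proof}
\emph{Step 1. We pass to a lower level, at which the iterates have models.} The length of $S$ in $X_k$ increases with $k$ and is at most $R$. So there is $T\in[n^\tau,2n^\tau]$ such that its lengths in $X^+=X_{T+2m_0}$ and $X^-=X_{T-2m_0}$ differ negligibly. The function $p_W$ is $\e$-calm on $X_T$. Hence we may assume that $S$ has diameter greater than $1$ in $X_T$. Then the inclusion $X^+\to X^-$ is $\eta$-isometric near $S$, with $\eta$ negligible.

Take two points of $S$ at distance $r_0/2$ in $X^+$. By (U1), the inclusion changes their distance negligibly. By the hypothesis, so does $f^{m_0}$. Thus $f^{m_0}\colon X^+\to X^-$ is also $\eta$-isometric near $S$, with $\eta$ negligible. For $0\le i\le m_0$ and $|k-T|\le m_0$ it factors as
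\[
X^+\xrightarrow{\ f^i\ }X_k\xrightarrow{\ f^{m_0-i}\ }X^- ,
\]
and the first factor is then $\eta$-isometric as well.

Let $\pi\colon\D\to X_T$ be as in \eqref{model}, with deck group $\Gamma$, and put $B=B(0,10R)$. We obtain two facts.
\begin{enumerate}
\item[(a)] Each $f^i$, $0\le i\le m_0$, has a model $g_i$ with negligible error.
\item[(b)] On and near the sets $f^i(\pi(B))$, $0\le i\le m_0$, the densities $\rho_k$ with $|k-T|\le m_0$ have ratios negligibly close to $1$.
\end{enumerate}
By (b) and the Schwarz lemma, an iterate $f^j$, $j\le m_0$, is $2$-Lipschitz for $\dist_T$ wherever it takes values in these sets. This allows us to compose approximate identities.

\emph{Step 2. We find the true period.} Some element of $\Gamma g_{m_0}$ moves all points of the connected set $\tS$ negligibly. As $\diam\tS>1$, this element is negligibly close to the identity. Let $m\le m_0$ be the least positive integer such that $\Gamma g_m$ contains an element $\exp v$ with
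\[
\|v\|_0\le1/(m_0Q^2).
\]
Then $f^m$ lifts to a holomorphic map $\ph$ which moves the points of $B(0,R+2)$ by $O(1/(m_0Q))$.

Let $\zeta\in\tS$ and $z=\pi(\zeta)$. By the Cauchy inequality, the first $m_0$ steps of the $\ph$-orbit of $\zeta$ are equal up to factors $1+o(1)$. Hence
\[
\tfrac12m_0\dist_\D(\ph(\zeta),\zeta)\le\dist_\D(\ph^{m_0}(\zeta),\zeta)
=\dist_T(f^{mm_0}(z),z)\le mn^{-1/9}.
\]
The last inequality follows from the hypothesis and the Schwarz lemma. Therefore $\ph$ moves the points of $\tS$ by at most $2n^{-1/9}$.

Suppose that $m\le r_*^{-2}$. By the Schwarz lemma, $f^m$ moves the points of each $f^j(S)$, $j\le W$, by $o(1)$ on the sphere. So each of these connected sets lies within $o(1)$ of one of the finitely many points of period at most $r_*^{-2}$. Then $\osc_Sp_W=o(1)$, and we are done.

From now on assume that $m>r_*^{-2}$. By the choice of $\beta$, the map $\ph$ moves the points within distance $1$ of $\tS$ by at most $n^{-\beta}$. Applying $f^j$ and using (a) and (b), we obtain:
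\begin{enumerate}
\item[(c)] If $y\in f^j(S)$, $0\le j<m$, then $f^m$ moves each point of $D(y,\delta_T(y)/10)$ by at most $Cn^{-\beta}\delta_T(y)$.
\end{enumerate}

\emph{Step 3. We reduce to points at which the lower iterates do not return.} Put $a=p_W\circ\pi$ and
\[
\mathcal V=\{v\in\mathfrak g:\exp v\in\Gamma g_i\text{ for some }0<i<m\}.
\]
By the minimality of $m$, the number $1/\|v\|_0$ is moderate for every $v\in\mathcal V$. Also $|p_W\circ f^i-p_W|\le8i/W$ is negligible for $i\le m$. So $a\circ\exp v-a$ is negligible on $B$. By Lemma~\ref{symm},
\begin{equation}\label{tube}
\osc\,\{a(\zeta):\zeta\in\tS,\ \|v\|_\zeta\le1\}\le C\e+o(1)\qquad(v\in\mathcal V).
\end{equation}

Fix $\theta$ as in Lemma~\ref{commute}, much smaller than $r_0$. Call $\zeta\in\tS$ \emph{thick} if $\|v\|_\zeta\ge\theta/2$ for all $v\in\mathcal V$. Let $\zeta_0\in\tS$ not be thick, and choose $v\in\mathcal V$ which minimizes $\|v\|_{\zeta_0}$. If $\|v\|_\zeta<\theta$ on all of $\tS$, then \eqref{tube} proves the lemma. Otherwise there is $\zeta_1\in\tS$ with $\|v\|_{\zeta_1}=\theta$.

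\emph{We claim that $\zeta_1$ is thick.} Suppose that $v'\in\mathcal V$ and $\|v'\|_{\zeta_1}<\theta/2$. The iterates modelled by $\exp v$ and $\exp v'$ commute. So $\pi\circ\exp v\circ\exp v'$ and $\pi\circ\exp v'\circ\exp v$ are negligibly close on $B(\zeta_1,1)$. Both products move $\zeta_1$ by much less than $r_0$. Hence the products themselves are negligibly close there. By Lemma~\ref{commute}, $v'-tv$ has negligible norm at $\zeta_1$, for some $|t|\le1/2$. Its norm at $\zeta_0$ is then negligible too, whereas $1/\|v\|_{\zeta_0}$ is moderate. Thus $\|v'\|_{\zeta_0}<\|v\|_{\zeta_0}$, contrary to the choice of $v$.

By \eqref{tube}, we may now assume that every value of $a$ on $\tS$ is within $C\e+o(1)$ of a value at a thick point.

\emph{Step 4. We count the values at thick points.} Let $\zeta=h(0)$ be thick, with $h\in G$. \emph{We claim that the frames $\Gamma g_jh$, $0\le j<m$, are $\theta/8$-separated.} Otherwise $\pi\circ g_{j'}=\pi\circ g_j\circ\exp v$ for some $0\le j<j'<m$ and some $v$ with $\|v\|_\zeta\le\theta/4$. So $f^{j'}\circ\pi$ and $f^j\circ\pi\circ\exp v$ are negligibly close near $\zeta$. Apply $f^{m-j}$, and recall that $f^m$ is within $o(1)$ of the identity near $S$. We find that $\pi\circ g_{j'-j}$ and $\pi\circ\exp v$ are within $o(1)$ of each other on $B(\zeta,1)$. Then $\mathcal V$ contains an element of norm at most $\theta/4+o(1)$ at $\zeta$. This contradicts thickness.

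By (U1), it follows that a unit ball of $X_T$ contains $f^j(\pi(\zeta))$ for at most $C$ values $j<m$.

Now let $\zeta_1,\dots,\zeta_k$ be thick points at which the values of $a$ differ pairwise by at least $10\e$. Put $y_{l,j}=f^j(\pi(\zeta_l))$ for $0\le j<m$. The function $p_W$ changes negligibly along each of these orbits, and it is $\e$-Lipschitz. So points with different indices $l$ are at distance at least $9$ in $X_T$. Hence the $km$ disks
\[
D_{l,j}=D(y_{l,j},\delta_T(y_{l,j})/10)
\]
cover each point at most $C$ times. In particular, at most $Cr_*^{-2}\le Cm$ of them have $\delta_T(y_{l,j})>r_*$.

Let $V$ consist of the critical values of $f^m$ and three points chosen once and for all. Then $|V|\le(2d-2)m+3$, and the hyperbolic area of $\hc\sm V$ is $2\pi(|V|-2)\le Cm$. Consider a disk $D_{l,j}$ with $r=\delta_T(y_{l,j})\le r_*$. By (c) and Lemma~\ref{two}, $V$ has two points in $D(y_{l,j},Kr)$ at distance at least $r/K$ from each other. It has a third point at a definite distance. Comparison with the sphere punctured at these three points shows that $D_{l,j}$ has hyperbolic area at least $1/C$ in $\hc\sm V$. Adding up, we get $km\le Cm$, that is, $k\le C$.

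Thus $a(\tS)$ is covered by at most $C$ intervals of length $C\e+o(1)$. Since $a(\tS)$ is itself an interval, the lemma follows.
\end{proof}

\subsection{General paths}

\begin{lem}\label{stretch}
Let $\gamma$ be a path in $\hc\sm f^{-n}(\La')$ whose length in $X_n$ is at most $R$. Then $\osc_\gamma p_N\le C\e+o(1)$, where $N=\lfloor n/3\rfloor$.
\end{lem}

\begin{proof}
Put $H=\lfloor n^{1/4}\rfloor$. Up to an error $o(1)$, the function $p_N$ is the mean of the functions $p_H\circ f^{kH}$, $0\le k<N/H$. Let $\ell_k$ be the length of $f^{kH}(\gamma)$ in $X_{n-2kH}$. These lengths do not increase, and $\ell_0\le R$. So $\ell_k-\ell_{k+1}\le n^{-1/2}$ for all but $n^{1/2}R=o(N/H)$ values of $k$.

Fix such a $k$, and put $S=f^{kH}(\gamma)$ and $L=n-2kH-H$. Note that $L-H\ge n/4$. It suffices to prove that $\osc_Sp_H\le C\e+o(1)$. This is clear from Lemma~\ref{calm} if $\ell_k\le1$, so assume that $\ell_k>1$.

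For $0\le i\le H$, the length of $f^i(S)$ in $X_L$ lies between $\ell_{k+1}$ and $\ell_k$. Hence $f^i\colon X_{L+H}\to X_L$ is $n^{-1/2}$-isometric near $S$. Let $\pi\colon\D\to X_L$ be as in \eqref{model}, and let $g_i$ be a model of $f^i$. The error is at most $n^{-1/2}Q^C$.

\emph{We show first that the images of $S$ are small on average until a close return occurs.} By (U2), there is a constant $C_1$ such that
\[
\diam f^i(S)\le Q^{C_1}\delta_L(\pi(g_i(0))).
\]
The set $\{\delta_L\ge s\}$ has hyperbolic area at most $Cs^{-2}$. By (U1), a $Q^{-2}$-separated family of frames over the set $\{\delta_L\ge Q^{-C_1-1}\}$ therefore has at most $M/Q$ members, where $M$ is a moderate integer.

Let $i_0$ be the least index such that the frames $\Gamma g_{i_0}$ and $\Gamma g_{i_0+m}$ are within $Q^{-2}$ of each other for some $m$ with $1\le m\le M$ and $i_0+m\le H$. If there is no such index, put $i_0=H$. Among any $M$ consecutive indices $i<i_0$, at most $M/Q$ have $\diam f^i(S)>1/Q$. Hence
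\[
\frac1H\sum_{i<i_0}\diam f^i(S)=o(1).
\]

It remains to consider the case $i_0<H$, and to bound the oscillation on $S$ of
\[
P=\frac1H\sum_{j=i_0}^{H-1}p\circ f^j .
\]
The function $a=P\circ\pi$ is $\e$-calm. By the choice of $i_0$, we have $\pi\circ g_{i_0+m}=\pi\circ g_{i_0}\circ\exp v$ for some $v$ with $\|v\|_0\le CQ^{-2}$. Hence
\begin{equation}\label{return}
\dist_L\bigl(f^{i_0+m}\circ\pi,\ f^{i_0}\circ\pi\circ\exp v\bigr)\le n^{-1/2}Q^C
\quad\text{on }B(0,5R).
\end{equation}
By the Schwarz lemma and (U2), the next $H$ iterates keep these two maps within $Cn^{-1/2}Q^C$ of each other on the sphere. A shift of time by $m$ changes $P$ by at most $8m/H$. Therefore
\[
|a\circ\exp v-a|\le n^{-1/4}Q^C\quad\text{on }B(0,5R).
\]

\emph{Suppose that $\|v\|_0\ge n^{-1/8}$.} We have $\|v\|_\zeta\le1$ on $\tS$. So Lemma~\ref{symm} gives
\[
\osc_SP\le C\e+n^{-1/8}Q^C=C\e+o(1).
\]

\emph{Suppose that $\|v\|_0<n^{-1/8}$.} By \eqref{return}, $f^m$ moves the points of $f^{i_0}(S)$ by at most $n^{-1/9}$ in $X_L$. By the Schwarz lemma, each path $f^j(S)$ with $i_0\le j<H$ satisfies the hypotheses of Lemma~\ref{periodic}, with $m_0=m$. Up to an error $O(W/H)$, the function $P$ is $W/H$ times a sum of at most $H/W$ of the functions $p_W\circ f^j$, $i_0\le j<H$. Again $\osc_SP\le C\e+o(1)$.
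\end{proof}

\begin{proof}[Proof of Theorem~\ref{paths}]
Join $x$ to $y$ by a path of length at most $A\log n$ in $\hc\sm f^{-n}(\La')$. Its length in $X_n$ is no greater. Cut it into at most $A/\lambda+1$ pieces of length at most $R$. By Lemma~\ref{stretch},
\[
|p_N(x)-p_N(y)|\le(A/\lambda+1)(C\e+o(1)).
\]
Neither $C$ nor $\lambda$ depends on $\e$. So it remains to take $\e$ small enough.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{assoc}(1)]
The claim is obvious if $Y$ contains a critical point. If $Y$ meets the Fatou set, then it contains an attracting or a parabolic cycle, and Fatou's theorem applies. If $Y=J$ and $J$ contains no critical point, then $f$ has a parabolic cycle; otherwise $J$ would be expanding \cite[\S11 and \S19]{mi}. Fatou's theorem applies again.

In the remaining case $Y\subsetneq J$ contains no critical point. Take $Z=Y$, and let $A$ be given by Proposition~\ref{apriori}. Given $\e'>0$, let $\La'$ be given by Theorem~\ref{paths}. This is legitimate because $A$ does not depend on the obstacle.

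For every large $n$, Proposition~\ref{apriori} applied to $\La'$ gives $x\in Y$ and $c\in\Crit$ at hyperbolic distance at most $A\log n$ in $\hc\sm f^{-n}(\La')$. Let $p=\dist(\cdot,Y)$ and $N=\lfloor n/3\rfloor$. Then $p_N(x)=0$, and so $p_N(c)\le\e'$. As $N$ runs through all large integers, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{assoc}(2)]
If $\mu$ charges the Fatou set, then it is carried by an attracting cycle, and Fatou's theorem applies. So assume that $\mu(J)=1$. Then $\mu(\Crit)=0$, since no critical point in $J$ is periodic.

Take $Z=\emptyset$, and put $A=3/\kappa$ with $\kappa$ from Lemma~\ref{defect}. Given $\e'>0$, consider the obstacle provided by Theorem~\ref{paths}. In this proof the sets $X_k$ refer to that obstacle. Since $\mu$ is ergodic and $\chi(\mu)\le0$, we have $\mu(\La_0)=0$. Thus $\mu(X_k)=1$ for all $k$.

Let $x_0,x_{-1},x_{-2},\dots$ be a backward orbit which is typical for the natural extension of $\mu$. Let $e_k\ge0$ be the expression in Lemma~\ref{defect} at the point $x_{-k-1}\in X_{k+1}$. Then
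\[
\sum_{k<n}e_k=\log\rho_n(x_{-n})-\log\rho_0(x_0)-\log|(f^n)'(x_{-n})| .
\]
The first term on the right tends to infinity, because $\delta_n\to0$ uniformly on $J$. Moreover,
\[
\liminf_{n\to\infty}\log|(f^n)'(x_{-n})|\le0 .
\]
If $\chi(\mu)<0$, this follows from the ergodic theorem. If $\chi(\mu)=0$, it follows from Atkinson's theorem \cite{at}: for an invertible ergodic probability preserving system, the Birkhoff sums of an integrable function with mean zero almost surely have $0$ as a limit point.

Hence $\sum e_k=\infty$, and $e_k\ge k^{-2}$ for infinitely many $k$. By Lemma~\ref{defect}, $\dist_n(x_{-n},\Crit)\le A\log n$ for infinitely many $n$. For large such $n$, Theorem~\ref{paths} gives a critical point $c$ with $|p_N(c)-p_N(x_{-n})|\le\e'$ for all test functions, where $N=\lfloor n/3\rfloor$.

By the ergodic theorem for the inverse of the natural extension, $\nu_N(x_{-n})\to\mu$. Thus for every $\e'>0$ there are arbitrarily large $N$ and critical points $c$ with
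\[
\sup_p\Bigl|\int p\,d\nu_N(c)-\int p\,d\mu\Bigr|\le2\e' .
\]
Since $\Crit$ is finite, one critical point serves for a sequence $\e'\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ineq}]
Choose pairwise disjoint neighborhoods $U_i$ of the sets $Y_i$, bounded in the polynomial case. By Theorem~\ref{assoc}(1), for every large $n$ and every $i$ there is a critical point $c_i$ with $\nu_n(c_i)(U_i)>2/3$.

If two critical points $c,c'$ have the same grand orbit, then $\nu_n(c)-\nu_n(c')$ tends to $0$ in total variation. Hence for large $n$ the points $c_1,\dots,c_k$ lie in different grand orbits. For a polynomial, an unbounded critical orbit visits $\bigcup U_i$ only finitely many times. So it is not among those chosen.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{conseq}]
Distinct minimal sets are disjoint. So Theorem~\ref{ineq} gives the first claim of (1), and it also gives (3). Part (2) follows from Theorem~\ref{assoc}(2).

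Finally, suppose that $f$ is injective on an expanding minimal set $Y$. Then $f|_Y$ is a homeomorphism, and the iterates of its inverse shrink all small balls of $Y$ uniformly. Hence $Y$ is covered by a fixed number of arbitrarily small sets, and is finite. This gives the second claim of (1).
\end{proof}

\end{document}
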